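\documentclass[10pt,a4paper]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[margin=2.6cm]{geometry}

\theoremstyle{plain}
\newtheorem{mainthm}{Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\G}{\mathbb{G}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\X}{\mathbb{X}}
\newcommand{\Q}{\mathcal{Q}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\PP}{\mathscr{P}}
\newcommand{\M}{\mathfrak{M}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\Gr}{\mathrm{Gr}}
\newcommand{\Tan}{\mathrm{Tan}}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\spn}{span}

\title{Marstrand--Mattila rectifiability criterion\\ in arbitrary codimension in Carnot groups}
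\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\paragraph*{Abstract}
Consider a measure on a Carnot group with positive lower density, finite upper density and flat tangents of any dimension. We prove that at almost every point all its tangents determine, up to sign, the same class in the cohomology of the Lie algebra. It follows that the measure is carried by intrinsic Lipschitz graphs whenever its tangents are complemented. The tangent subgroup itself need not be unique: we give a counterexample with complemented tangents of codimension $2$ in $\HH^1\times\R$. In the Heisenberg group $\HH^n$ we show that flatness forces uniqueness exactly in the dimensions outside $\{3,\ldots,n+1\}$. In the remaining dimensions even the existence of the density does not force it, whatever the homogeneous distance.

\section*{Introduction}

The following criterion is due to J. M. Marstrand \cite{Marstrand}, P. Mattila \cite{Mattila} and D. Preiss \cite{Preiss}. It is the last step in the proof that Euclidean measures with density are rectifiable.

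\begin{mainthm}\label{th:eu}
Let $\phi$ be a Radon measure on $\R^n$ whose lower and upper $h$-densities are positive and finite almost everywhere. Suppose that at $\phi$-almost every point each tangent measure is a multiple of the Lebesgue measure of some $h$-plane. Then $\phi$ is $h$-rectifiable, and in particular its tangent is unique almost everywhere.
\end{mainthm}

Let $\G$ be a Carnot group with Lie algebra $\mathfrak g$, topological dimension $N$ and homogeneous dimension $\Q$, and let $1\le h\le\Q-1$. A measure on $\G$ is \emph{flat} of dimension $h$ if it is a Haar measure of a homogeneous subgroup of Hausdorff dimension $h$. We write $\M(h)$ for the set of these measures. Following A. Merlo \cite{Merlo}, a Radon measure $\phi$ is called \emph{$\PP_h^*$-rectifiable} if:
\[
0<\Theta^h_*(\phi,x)\le\Theta^{h,*}(\phi,x)<\infty\quad\text{and}\quad\Tan_h(\phi,x)\subseteq\M(h)\qquad\text{for $\phi$-almost every }x.
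\]
It is called \emph{$\PP_h$-rectifiable} if, in addition, at almost every point all the tangents are supported on the same subgroup. To extend Theorem \ref{th:eu} one has to decide whether a $\PP_h^*$-rectifiable measure is carried by countably many reasonable surfaces, and whether it is $\PP_h$-rectifiable.

Both questions have a positive answer in two known cases. For $h=\Q-1$, Merlo \cite{Merlo} proved that $\phi$ is carried by $C^1_\G$-hypersurfaces. Together with \cite{MerloGeom}, this gives Preiss's theorem in codimension $1$ in the Heisenberg groups with the Kor\'anyi distance. G. Antonelli and Merlo \cite{AM} then treated measures whose tangents have a \emph{normal} complementary subgroup, a situation in which the splitting projections are Lipschitz. They left open the case of general complemented tangents. They also suggested that the method of \cite{Merlo} should extend to co-horizontal tangents, that is, to those with a horizontal complement.

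We answer both questions for complemented tangents by finding a quantity that cannot change from one scale to another. In exponential coordinates a flat measure has the form $\nu=\lambda\mathcal H^k_{eu}\llcorner V$, with $k=\dim V$. We define its \emph{normal covector}, up to sign, as:
\begin{equation}\label{eq:normal}
\sigma_\nu:=\lambda^{-1}e^1\wedge\ldots\wedge e^{N-k},
\end{equation}
where $e^1,\ldots,e^{N-k}$ is an orthonormal basis of the annihilator of $V$. As a left-invariant form $\sigma_\nu$ is closed, so it has a class $[\sigma_\nu]$ in the Lie algebra cohomology $H^*(\mathfrak g)$. We call $V$ \emph{rigid} if $\{\nu\}$ is a connected component of $\{\nu'\in\M(h):[\sigma_{\nu'}]=\pm[\sigma_\nu]\}$. This condition does not depend on $\lambda$. Our main result is the following.

\begin{mainthm}\label{th:main}
Let $\phi$ be a $\PP_h^*$-rectifiable measure on a Carnot group $\G$, where $1\le h\le\Q-1$.
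\begin{itemize}
\item[(i)] For $\phi$-almost every $x$ we have $[\sigma_\nu]=\pm[\sigma_{\nu'}]$ for all $\nu,\nu'\in\Tan_h(\phi,x)$.
\item[(ii)] If at $\phi$-almost every point at least one tangent is supported on a complemented subgroup, then $\phi$-almost all of $\G$ is covered by countably many intrinsic Lipschitz graphs over subgroups of Hausdorff dimension $h$.
\item[(iii)] At $\phi$-almost every point where at least one tangent is supported on a rigid subgroup, the tangent measure is unique and the $h$-density exists.
\end{itemize}
\end{mainthm}

Subgroups of codimension $1$ and subgroups with a normal complement are rigid, so (iii) contains the uniqueness statements of \cite{Merlo} and \cite{AM}. Further rigid families are listed in Proposition \ref{prop:rigid}. The conclusion of (ii) was known for $\PP_h$-rectifiable measures \cite{AMdens}. It cannot be reached by first proving $\PP_h$-rectifiability, since this already fails for co-horizontal tangents of codimension $2$:

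\begin{mainthm}\label{th:counter}
On $\HH^1\times\R$, where $\Q=5$, there is a non-zero $\PP^*_3$-rectifiable measure $\phi$ with the following property. At $\phi$-almost every point the tangents are supported on infinitely many different subgroups. All of these are normal, and are complemented by one fixed horizontal subgroup.
\end{mainthm}

In the Heisenberg groups we settle the problem in every dimension.

\begin{mainthm}\label{th:heis}
Endow $\HH^n$ with any homogeneous left-invariant distance and let $1\le h\le 2n+1$.
\begin{itemize}
\item[(i)] If $h\le2$ or $h\ge n+2$, every $\PP_h^*$-rectifiable measure is $\PP_h$-rectifiable. If $h\ge n+2$, it is also carried by countably many $C^1_{\HH^n}$-surfaces of codimension $2n+2-h$.
\item[(ii)] If $3\le h\le n+1$, there is a non-zero $\PP_h^*$-rectifiable measure $\phi$ such that, for $\phi$-almost every $x$:
\[
\lim_{r\to0}\frac{\phi(B(x,r))}{r^h}=1,
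\]
and the tangents at $x$ are not all supported on the same subgroup.
\end{itemize}
\end{mainthm}

The new range in (i) is $n+2\le h\le 2n$. Part (ii) gives a negative answer in $\HH^n$, $n\ge2$, to the Density Problem of \cite{Merlo}, which asks for a distance such that the measures with density are exactly the $\PP$-rectifiable ones.

\medskip

Let us outline the proof of Theorem \ref{th:main}(i). It uses neither projections on subgroups nor dyadic cubes. We fix a compact set $E$ on which the blow-ups become flat uniformly, and we work in the space $\G\times(0,\infty)$ of locations and scales. Near $E$, the planes that approximate $\phi$ at the various scales are glued into one closed form $\Omega$, the pull-back of a Thom form. Given a closed left-invariant form $\eta$ of weight $h$, the slice of $\Omega\wedge\eta$ at height $r$ is a signed measure on $\G$. Its density with respect to $\phi$ is roughly $\sigma_\nu\wedge\eta$, where $\nu$ is the flat measure seen at scale $r$.

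We test these slices against a function living at scale $R$ and compare different heights by Stokes's theorem. Two errors appear. The derivative of the test function costs $r/R$ at each dyadic scale $r$, which is summable. The cut-off around $E$ costs the measure of the holes of $E$, which is negligible at density points. Hence $\sigma_\nu\wedge\eta$ equals the value of a single bounded function at a Lebesgue point, and it cannot depend on $\nu$.

The counterexamples exploit the freedom that is left, namely adding an exact form to $\sigma_\nu$. A corrugation of relative amplitude $\varepsilon$ of a smooth surface changes its normal covector by an exact term of size $\varepsilon^2$, plus an oscillating term of the same size. With amplitudes $\varepsilon_j\approx j^{-1/2}$ the limit surface has flat tangents and the oscillating terms form a convergent series. The exact terms do not, and they can be used to steer the tangent.

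Several ingredients come from earlier work. Gluing approximating planes goes back to Reifenberg \cite{Reifenberg}, and orienting them coherently is a step in \cite{DS} and \cite{Merlo}. The idea of proving uniqueness of blow-ups by differentiating a current without boundary is used by D. Vittone \cite{Vittone} in his Rademacher theorem for intrinsic Lipschitz graphs in $\HH^n$. There the graph is given in advance, whereas here the cycle has to be built from the measure. Our iteration is modelled on Nash's \cite{Nash}. The effect of small oscillations on the measure of vertical curves was studied in \cite{Koz} and \cite{AY}. Finally, \cite{JNGV} constructs intrinsic Lipschitz graphs with non-unique blow-ups; in contrast with Theorem \ref{th:counter}, none of those blow-ups is a subgroup.

\section*{Structure of the paper}

Section \ref{sec:prel} collects the background on groups, forms and tangent measures. Section \ref{sec:class} contains the proof of Theorem \ref{th:main}(i). Section \ref{sec:rot}, which is independent of Section \ref{sec:class}, constructs measures whose tangents follow a prescribed recursion. In Section \ref{sec:end} we complete the proofs of Theorems \ref{th:main}, \ref{th:counter} and \ref{th:heis}. Appendix \ref{app} contains the linear algebra on rigid subgroups.

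\section*{Notation}

\begin{tabular}{ll}
$|\cdot|$, $\langle\cdot,\cdot\rangle$ & Euclidean norm and scalar product,\\
$d$, $\|\cdot\|$, $B(x,r)$ & homogeneous distance, its norm and its open balls,\\
$\dd$ & exterior derivative,\\
$\Gr(h)$ & homogeneous subgroups of Hausdorff dimension $h$,\\
$\mathcal H^k_{eu}$, $\mathcal L^k$ & Euclidean Hausdorff measure and Lebesgue measure,\\
$\phi_{x,r}$ & the rescaled measure $r^{-h}T_{x,r}\phi$,\\
$(\sigma\,|\,\eta)$ & wedge pairing of covectors of complementary degrees.
\end{tabular}

\medskip
\noindent The letter $C$ denotes a constant that may change from line to line.

\section{Preliminaries}\label{sec:prel}

The four subsections below concern subgroups, left-invariant forms, tangent measures and regular surfaces.

\subsection{Carnot groups and their subgroups}

We identify $\G$ with $\mathfrak g=V_1\oplus\ldots\oplus V_s=\R^N$ through the exponential map, and we fix a scalar product for which the layers are orthogonal. The dilation $\delta_r$ acts on $V_i$ as multiplication by $r^i$. The $i$-th component of the product is $(p*q)_i=p_i+q_i+\mathscr Q_i(p,q)$, where $\mathscr Q_i$ is a polynomial in the components of index less than $i$. We fix a left-invariant distance $d$ with $d(\delta_rp,\delta_rq)=rd(p,q)$, and we set $\|p\|:=d(0,p)$.

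Homogeneous subgroups are the subalgebras $V=\bigoplus_i(V\cap V_i)$, and their Hausdorff dimension is $\sum_ii\dim(V\cap V_i)$. Thus $\Gr(h)$ is a compact subset of a finite disjoint union of Euclidean Grassmannians. Two homogeneous subgroups $V,L$ are \emph{complementary} if $V\cap L=\{0\}$ and $\G=V*L$.

\begin{lemma}\label{lem:coord}
Let $V\in\Gr(h)$ and let $W$ be a dilation-invariant linear subspace with $V\oplus W=\R^N$. Then $(v,w)\mapsto v*w$ is a diffeomorphism of $V\times W$ onto $\G$. If $W=V^\perp$, its Jacobian is $1$, and the second component $w_V:\G\to V^\perp$ of its inverse is a polynomial map whose coefficients depend continuously on $V$. Moreover, for $v\in V$:
\[
w_V(v*p)=w_V(p),\qquad w_V(\delta_rp)=\delta_rw_V(p),\qquad\dist(p,V)\le\|w_V(p)\|,
\]
and the differential of $w_V$ at $0$ is the orthogonal projection on $V^\perp$.
\end{lemma}

\begin{proof}
The equations $v_i+w_i=p_i-\mathscr Q_i(v,w)$ are solved uniquely, one layer after the other, by applying the linear projections on $V$ and $W$. In the coordinates $v+w$ the differential is triangular with ones on the diagonal, and it is the identity at $0$. The two identities follow from uniqueness, and the inequality from $d(v,v*w)=\|w\|$.
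\end{proof}

In particular $V$ and $L$ are complementary if $V\oplus L=\R^N$. The converse also holds, since $\G=V*L$ forces $\dim V+\dim L\ge N$ by Sard's theorem.

\subsection{Left-invariant forms}

Let $\theta^1,\ldots,\theta^N$ be the left-invariant $1$-forms dual to an orthonormal basis adapted to the layers, and let $\kappa_a$ be the index of the layer of the $a$-th basis vector. We identify left-invariant $m$-forms with the space $\Lambda^m$ of $m$-covectors. The \emph{weight} of $\theta^{a_1}\wedge\ldots\wedge\theta^{a_m}$ is $\kappa_{a_1}+\ldots+\kappa_{a_m}$. The operator $\dd:\Lambda^m\to\Lambda^{m+1}$ commutes with dilations, so it preserves weights. Its cohomology is $H^*(\mathfrak g)$; in particular, a covector is called \emph{exact} if it is the differential of a left-invariant form. The form $\mathrm{vol}:=\theta^1\wedge\ldots\wedge\theta^N$ induces the Lebesgue measure. For $\sigma\in\Lambda^m$ and $\eta\in\Lambda^{N-m}$ we define $(\sigma\,|\,\eta)$ by $\sigma\wedge\eta=(\sigma\,|\,\eta)\mathrm{vol}$.

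\begin{lemma}\label{lem:dual}
The normal covector of a flat measure is closed. A covector $\sigma\in\Lambda^m$ is exact if and only if $(\sigma\,|\,\eta)=0$ for every closed $\eta\in\Lambda^{N-m}$.
\end{lemma}

\begin{proof}
Choose the basis so that the annihilator of $V$ is spanned by $\{\theta^a:a\in I\}$. Let $a\in I$. Since $V$ is a subalgebra, $\dd\theta^a$ is a combination of terms $\theta^b\wedge\theta^c$ with $b\in I$. In each term $\kappa_b+\kappa_c=\kappa_a$, so $b\ne a$. The Leibniz rule now gives $\dd\bigwedge_{a\in I}\theta^a=0$.

The second claim is Poincar\'e duality for $\mathfrak g$. The operator $\dd$ vanishes on $\Lambda^{N-1}$, where all weights are smaller than $\Q$. Hence $(\dd\beta\,|\,\eta)=\pm(\beta\,|\,\dd\eta)$ for $\beta\in\Lambda^{m-1}$. So the closed $(N-m)$-covectors are the annihilator of the exact $m$-covectors for a non-degenerate pairing.
\end{proof}

\subsection{Densities and tangents of Radon measures}

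The densities $\Theta^h_*(\phi,x)$ and $\Theta^{h,*}(\phi,x)$ are the lower and upper limits of $r^{-h}\phi(B(x,r))$ as $r\to0$. We set $T_{x,r}\phi(E):=\phi(x*\delta_rE)$ and $\phi_{x,r}:=r^{-h}T_{x,r}\phi$. The set $\Tan_h(\phi,x)$ consists of the weak limits of $\phi_{x,r_i}$ along sequences $r_i\to0$. Weak convergence of Radon measures is metrizable, and we fix a metric for it. The map $(x,r,\phi)\mapsto T_{x,r}\phi$ is continuous.

If $\nu\in\M(h)$ is supported on $V$, then $\nu_{y,r}=\nu$ for all $y\in V$ and $r>0$. In particular $\nu(\partial B(0,1))=0$. The map $(\lambda,V)\mapsto\nu=\lambda\mathcal H_{eu}^{\dim V}\llcorner V$ is a homeomorphism of $(0,\infty)\times\Gr(h)$ onto $\M(h)$. Indeed, it is continuous and bijective, $\Gr(h)$ is compact, and $\nu(B(0,1))$ is comparable with $\lambda$.

\begin{lemma}\label{lem:tan}
Suppose that $0<\Theta^h_*(\phi,\cdot)\le\Theta^{h,*}(\phi,\cdot)<\infty$ almost everywhere.
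\begin{itemize}
\item[(i)] The Lebesgue differentiation theorem holds for $\phi$. Consequently, for every Borel set $E$, at almost every $x\in E$ the measures $\phi$ and $\phi\llcorner E$ have the same densities, and the same blow-ups along any sequence of radii.
\item[(ii)] For almost every $x$ the set $\Tan_h(\phi,x)$ is non-empty, compact and connected, and the distance of $\phi_{x,r}$ from it tends to $0$ as $r\to0$.
\end{itemize}
\end{lemma}

\begin{proof}
We have $\limsup_{r\to0}\phi(B(x,2r))/\phi(B(x,r))<\infty$ almost everywhere, and this implies the differentiation theorem, see \cite[Section 3.4]{HKST}. If $\Theta^{h,*}(\phi,x)<\infty$, the closures of the sets $\{\phi_{x,r}:0<r\le t\}$ are compact and connected, and they decrease to $\Tan_h(\phi,x)$ as $t\to0$.
\end{proof}

\subsection{Regular surfaces and intrinsic graphs}

Let $V,L$ be complementary and write $p=p_V*p_L$ with $p_V\in V$ and $p_L\in L$. A set $\Gamma$ is an \emph{intrinsic Lipschitz graph} over a subset of $V$ if, for some constant $C$:
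\begin{equation}\label{eq:graph}
\|(x^{-1}y)_L\|\le C\|(x^{-1}y)_V\|\qquad\text{for all }x,y\in\Gamma,
\end{equation}
see \cite{FS}. A function is of class $C^1_\G$ if it is continuous together with its horizontal gradient $\nabla_\G$. A \emph{$C^1_\G$-surface of codimension $m$} is a set that is locally the zero set of an $\R^m$-valued $C^1_\G$ map whose horizontal gradient has rank $m$. We need the following case of Whitney's extension theorem.

\begin{theorem}[{\cite[Theorem 5.2]{FSSC}}]\label{th:whitney}
Let $E\subseteq\G$ be compact and let $\mathfrak n:E\to V_1$ be continuous. Suppose that $\langle\mathfrak n(x),x^{-1}y\rangle=o(d(x,y))$ uniformly for $x,y\in E$ as $d(x,y)\to0$. Then there is $f\in C^1_\G(\G)$ with $f=0$ and $\nabla_\G f=\mathfrak n$ on $E$.
\end{theorem}

\section{The cohomology class of flat tangents is unique}\label{sec:class}

In this section $\phi$ is a fixed $\PP^*_h$-rectifiable measure, and we prove Theorem \ref{th:main}(i). In Subsection \ref{sub:unif} we reduce to compact sets on which the approximating planes can be oriented. In Subsection \ref{sub:form} we glue these planes into a closed form. Its slices are compared in Subsection \ref{sub:stokes} and blown up in Subsection \ref{sub:blow}.

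\subsection{Uniform sets and orientations}\label{sub:unif}

\begin{definition}
A compact set $E\subseteq\G$ is \emph{uniform} if there is a compact set $\mathfrak K\subseteq\M(h)$, whose elements are supported on subgroups of the same topological dimension $k$, such that:
\[
\lim_{r\to0}\ \sup_{x\in E}\dist(\phi_{x,r},\mathfrak K)=0.
\]
\end{definition}

If $E$ is uniform, $x_i\in E$ and $r_i\to0$, then a subsequence of $\phi_{x_i,r_i}$ converges to an element of $\mathfrak K$.

\begin{lemma}\label{lem:cover}
Countably many uniform sets cover $\phi$-almost all of $\G$.
\end{lemma}

\begin{proof}
For $k,l\in\N$ let $\mathfrak K_{k,l}$ be the compact set of the measures $\lambda\mathcal H^k_{eu}\llcorner V$ with $V\in\Gr(h)$, $\dim V=k$ and $1/l\le\lambda\le l$. By Lemma \ref{lem:tan}(ii), for almost every $x$ the set $\Tan_h(\phi,x)$ lies in a single $\mathfrak K_{k,l}$. At such a point the lower semicontinuous functions $x\mapsto\sup_{r<1/i}\dist(\phi_{x,r},\mathfrak K_{k,l})$ tend to $0$ as $i\to\infty$. We conclude by Egorov's theorem and inner regularity.
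\end{proof}

\begin{lemma}\label{lem:near}
Let $E$ be uniform, $x_i,y_i\in E$ and $r_i\to0$. Suppose that $\phi_{x_i,r_i}\rightharpoonup\nu$, that $\delta_{1/r_i}(x_i^{-1}y_i)\to y$ and that $t_i/r_i\to t\in(0,\infty)$. Then $y\in\supp\nu$ and $\phi_{y_i,t_i}\rightharpoonup\nu$.
\end{lemma}

\begin{proof}
By continuity $\phi_{y_i,t_i}\rightharpoonup\nu_{y,t}$. This limit belongs to $\mathfrak K$, so its support contains $0$. Hence $y\in\supp\nu$, and then $\nu_{y,t}=\nu$.
\end{proof}

Put $m:=N-k$ and let $\Sigma\subseteq\Lambda^m$ be the compact manifold of simple unit covectors. Each $o\in\Sigma$ has a $k$-dimensional kernel $V_o$, and it orients $V_o^\perp$. The set $\Sigma_h:=\{o\in\Sigma:V_o\in\Gr(h)\}$ is compact. Note that the normal covector of $\lambda\mathcal H^k_{eu}\llcorner V_o$ is $\pm o/\lambda$.

\begin{lemma}\label{lem:orient}
Every uniform set is a finite union of uniform sets $E$ for which there are $j_0\in\N$ and covectors $o(x,j)\in\Sigma_h$, defined for $x\in E$ and $j\ge j_0$, such that:
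\begin{itemize}
\item[(i)] if $x_i\in E$, $j_i\to\infty$ and $\phi_{x_i,2^{-j_i}}\rightharpoonup\nu$, then $V_{o(x_i,j_i)}\to\supp\nu$,
\item[(ii)] for every $a\in\N$, the supremum of $|o(x,j)-o(y,l)|$ over all $x,y\in E$ and $l$ with $d(x,y)\le a2^{-j}$ and $|l-j|\le a$ tends to $0$ as $j\to\infty$.
\end{itemize}
\end{lemma}

\begin{proof}
Choose an element of $\mathfrak K$ nearest to $\phi_{x,2^{-j}}$ and let $V_{o(x,j)}$ be its support. This defines $o(x,j)$ up to sign and gives (i). Let $\Delta_j$ be the supremum of $\min_\pm|o(x,i)\pm o(y,l)|$ over $i\ge j$, $l\in\{i,i+1\}$ and $d(x,y)\le2^{-i}$. By (i), Lemma \ref{lem:near} and compactness, $\Delta_j\to0$. Fix $j_0$ with $\Delta_{j_0}<1/4$ and split the set into finitely many compact pieces $E$ of diameter at most $2^{-j_0}$.

On each piece fix a point $x_0$ and a sign for $o(x_0,j_0)$. Choose the other signs so that $|o(x,j_0)-o(x_0,j_0)|\le\Delta_{j_0}$ and $|o(x,j+1)-o(x,j)|\le\Delta_j$. We claim that:
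\[
|o(x,j)-o(y,j)|\le\Delta_j\qquad\text{whenever }d(x,y)\le2^{-j}.
\]
For $j=j_0$ the left-hand side is less than $1/2$. For $j>j_0$ it is less than $3/4$, by induction and the triangle inequality. In both cases $|o(x,j)+o(y,j)|>1$, so the claim follows from the definition of $\Delta_j$. Finally, in the situation of (ii) we pass through the generation $j-a$ and obtain $|o(x,j)-o(y,l)|\le(3a+1)\Delta_{j-a}$.
\end{proof}

For the rest of the section $E$ is a fixed set as in Lemma \ref{lem:orient}.

\subsection{Construction of a closed form on the space of locations and scales}\label{sub:form}

Let $\X:=\G\times(0,\infty)$. For $z=(x,t)\in\X$ we define $\A_z(p,r):=(x*\delta_tp,tr)$, so that $\A_z\circ\A_{z'}=\A_{\A_z(z')}$. We give $\X$ the Riemannian metric for which the forms $r^{-\kappa_a}\theta^a$ and $\dd r/r$ are orthonormal. The maps $\A_z$ are isometries, and the volume element is $r^{-\Q-1}dp\,dr$. Norms of forms on $\X$ refer to this metric.

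Consider the oriented vector bundle $\{(o,w):o\in\Sigma,\ w\in V_o^\perp\}$ over $\Sigma$. It has a Thom form, that is, a closed, compactly supported $m$-form with integral $1$ on every fibre \cite[\S6]{BT}. After rescaling the fibres we may assume that it is supported in $\{\|w\|<1\}$. Let $\pi:O\to\Sigma$ be a smooth retraction of an open neighbourhood $O\subseteq\Lambda^m$ of $\Sigma$. We pull the Thom form back by the map that sends $(o,w)\in O\times\R^N$ to $\pi(o)$ and to the orthogonal projection of $w$ on $V_{\pi(o)}^\perp$. The result is a closed $m$-form $\tau$ on $O\times\R^N$ such that, for every $o\in\Sigma$:
\begin{itemize}
\item[(T1)] $\tau$ has integral $1$ on $\{o\}\times V_o^\perp$,
\item[(T2)] $\tau$ vanishes in a neighbourhood of $(o,w)$ whenever $w\in V_o^\perp$ and $\|w\|\ge1$.
\end{itemize}
For $o\in\Sigma_h$ we define on $\X$ the model map and the model form:
\[
F^o(p,r):=\big(o,\delta_{1/r}w_{V_o}(p)\big),\qquad\Omega^o:=(F^o)^*\tau.
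\]
By Lemma \ref{lem:coord}, $F^o$ depends continuously on $o$ in $C^1_{loc}(\X)$, and:
\begin{equation}\label{eq:model}
F^o\circ\A_{(y,t)}=F^o\quad\text{if }y\in V_o,\qquad\quad\Omega^o(p,r)=0\quad\text{if }\dist(p,V_o)\ge r.
\end{equation}

\begin{lemma}\label{lem:model}
For every $o\in\Sigma_h$, $\eta\in\Lambda^k$ and $f\in C_c(\G)$ we have:
\[
\lim_{\varepsilon\to0}\int_{\G\times\{\varepsilon\}}f\,\Omega^o\wedge\eta=(o\,|\,\eta)\int_{V_o}f\,d\mathcal H^k_{eu}.
\]
\end{lemma}

\begin{proof}
Let $V:=V_o$. The restriction of $\tau$ to $\{o\}\times V^\perp$ is $\beta(w)\,o$, where $\beta$ has compact support and $\int\beta=1$ by (T1). Write $w_V^*o\wedge\eta=J\,\mathrm{vol}$. By Lemma \ref{lem:coord}, the function $J$ is continuous, it is invariant under left translations by $V$, and $J(0)=(o\,|\,\eta)$. The change of variables $p=v*\delta_\varepsilon w$ turns the integral into:
\[
\int_{V^\perp}\int_Vf(v*\delta_\varepsilon w)\,J(\delta_\varepsilon w)\,\beta(w)\,dv\,dw,
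\]
and dominated convergence applies.
\end{proof}

We now glue translated and dilated copies of the model maps. For $j\ge j_0$ let $E_j$ be a maximal $2^{-j}$-separated subset of $E$, and let $\mathcal Z:=\{(x,2^{-j}):j\ge j_0,\ x\in E_j\}$. Fix $\zeta,\psi\in C_c^\infty(\X;[0,1])$ such that:
\[
\zeta=1\text{ on }\overline{B(0,6)}\times[1/2,1],\qquad\supp\zeta\subseteq B(0,7)\times(1/4,2),\qquad\psi=1\text{ on }\supp\zeta.
\]
For $z=(x,2^{-j})\in\mathcal Z$ put $\zeta_z:=\zeta\circ\A_z^{-1}$, $\psi_z:=\psi\circ\A_z^{-1}$ and $F_z:=F^{o(x,j)}\circ\A_z^{-1}$. A volume count shows that the supports of the $\psi_z$ form a locally finite family with bounded overlap. We define:
\[
\chi:=1-\prod_{z\in\mathcal Z}(1-\zeta_z),\qquad U:=\Big\{\sum_{z\in\mathcal Z}\psi_z>\frac12\Big\},\qquad F:=\frac{\sum_z\psi_zF_z}{\sum_z\psi_z}:U\to\Lambda^m\times\R^N.
\]
Then $\supp\chi\subseteq U$ and $|\dd\chi|\le C$, and $\dist(p,E)\le Cr$ for $(p,r)\in U$. Moreover, for $r\le2^{-j_0}$:
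\begin{equation}\label{eq:chi}
\chi(p,r)=1\quad\text{if }\dist(p,E)\le5r,\qquad\quad(p,r)\notin\supp\chi\quad\text{if }\dist(p,E)>28r.
\end{equation}

\begin{proposition}\label{prop:conv}
Let $x_i\in E$ and $r_i\to0$, and put $\A_i:=\A_{(x_i,r_i)}$. After passing to a subsequence, there are $o\in\Sigma_h$ and $\lambda>0$ such that $\phi_{x_i,r_i}\rightharpoonup\lambda\mathcal H^k_{eu}\llcorner V_o$ and the following holds. For every compact $K\subseteq\X$, the maps $F\circ\A_i-F^o$ and their first derivatives tend to $0$ uniformly on $K\cap\A_i^{-1}(U)$.
\end{proposition}

\begin{proof}
Define $j_i$ by $2^{-j_i-1}<r_i\le2^{-j_i}$. Take a subsequence along which $\phi_{x_i,r_i}\rightharpoonup\nu$ and $o(x_i,j_i)\to o$. Lemmas \ref{lem:near} and \ref{lem:orient}(i) give $V_o=\supp\nu$.

Let $\mathcal Z_i$ be the set of those $z=(y,2^{-l})\in\mathcal Z$ for which $\supp(\psi_z\circ\A_i)$ meets $K$. For such $z$ the point:
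\[
z':=\A_i^{-1}(z)=\big(\delta_{1/r_i}(x_i^{-1}y),\,2^{-l}/r_i\big)
\]
lies in a compact subset of $\X$ that does not depend on $i$. Hence $o(y,l)\to o$ uniformly for $z\in\mathcal Z_i$, by Lemma \ref{lem:orient}(ii). By Lemma \ref{lem:near}, every cluster point of the points $z'$ as $i\to\infty$ lies in $V_o\times(0,\infty)$. Since $F_z\circ\A_i=F^{o(y,l)}\circ\A_{z'}^{-1}$, the first identity in \eqref{eq:model} shows that $F_z\circ\A_i\to F^o$ in $C^1(K)$, uniformly for $z\in\mathcal Z_i$. This proves the claim, because on $U$ the weights $\psi_z/\sum\psi_z$ have sum $1$, bounded overlap and bounded differentials.
\end{proof}

\begin{proposition}\label{prop:omega}
There are $0<r_1<2^{-j_0}$ and $C>0$ such that on $U\cap\{r<r_1\}$:
\begin{itemize}
\item[(i)] $F$ takes values in $O\times\R^N$, so that $\Omega:=F^*\tau$ is a well defined closed $m$-form,
\item[(ii)] $|\Omega|\le C$,
\item[(iii)] if $\Omega(p,r)\ne0$, then $r^h\le C\phi(B(p,2r))$.
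\end{itemize}
\end{proposition}

\begin{proof}
It suffices to show that every sequence $(p_i,r_i)\in U$ with $r_i\to0$ has a subsequence along which the three claims hold with some constant. Pick $x_i\in E$ with $d(x_i,p_i)\le Cr_i$. We may assume that $\delta_{1/r_i}(x_i^{-1}p_i)\to q$ and that Proposition \ref{prop:conv} applies. Then $F(p_i,r_i)\to(o,w_{V_o}(q))$, and $|\dd F(p_i,r_i)|$ is bounded because the $\A_i$ are isometries. This gives (i) and (ii). If $\Omega(p_i,r_i)\neq0$ for infinitely many $i$, then (T2) yields $\dist(q,V_o)\le\|w_{V_o}(q)\|<1$. Therefore:
\[
\liminf_{i\to\infty}r_i^{-h}\phi(B(p_i,2r_i))\ge\lambda\mathcal H^k_{eu}\big(V_o\cap B(q,3/2)\big)>0.\qedhere
\]
\end{proof}

\subsection{Comparison of the slices}\label{sub:stokes}

Fix a closed covector $\eta\in\Lambda^k$ of weight $h$ and regard it as a closed form on $\X$. Its norm at $(p,r)$ is a constant multiple of $r^h$. For $0<r<r_1$ we define a signed measure $I_r$ on $\G$ by:
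\[
I_r(f):=\int_{\G\times\{r\}}f\,\chi\,\Omega\wedge\eta,
\]
where $\chi\Omega$ is extended by zero outside $U$.

\begin{proposition}\label{prop:stokes}
There is a bounded Borel function $g_\eta:E\to\R$ with the following property. Let $f\in C^\infty_c(B(0,1))$, $x\in E$, $0<R<r_1$ and $0<\varepsilon<1/2$, and set $f_R(p):=f(\delta_{1/R}(x^{-1}p))$. Then:
\begin{equation}\label{eq:stokes}
\Big|I_{\varepsilon R}(f_R)-\int_Ef_R\,g_\eta\,d\phi\Big|\le C\varepsilon\,\phi(B(x,2R))+C\phi(B(x,2R)\setminus E),
\end{equation}
where $C$ does not depend on $x$, $R$ and $\varepsilon$.
\end{proposition}

\begin{proof}
Let $S_r$ be the set of those $p$ for which $(p,r)\in\supp\chi$ and $\Omega(p,r)\ne0$. By Proposition \ref{prop:omega}(iii) and Fubini's theorem, every Borel function $u\ge0$ satisfies:
\begin{equation}\label{eq:fubini}
r^{h-\Q}\int_{S_r}u\,dp\le Cr^{-\Q}\int_{S_r}u(p)\,\phi(B(p,2r))\,dp\le C\int\sup_{S_r\cap B(y,2r)}u\ d\phi(y),
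\end{equation}
where the supremum over the empty set is $0$.

The density of $I_r$ with respect to the Lebesgue measure vanishes outside $S_r$ and is bounded by $Cr^{h-\Q}$. From \eqref{eq:chi} and \eqref{eq:fubini} we see that the $I_r$ have uniformly bounded mass and support. Since $E$ is compact, we also get $\limsup_{r\to0}|I_r(u)|\le C\int_E|u|\,d\phi$ for every continuous $u$. Thus along some sequence $t_l\to0$ the measures $I_{t_l}$ converge weakly to $g_\eta\,\phi\llcorner E$, for a bounded Borel function $g_\eta$.

Since $\Omega$ and $\eta$ are closed, $\dd(f_R\chi\Omega\wedge\eta)=(\chi\,\dd f_R+f_R\,\dd\chi)\wedge\Omega\wedge\eta$. Stokes's theorem on $\G\times[t_l,\varepsilon R]$ gives:
\begin{equation}\label{eq:two}
|I_{\varepsilon R}(f_R)-I_{t_l}(f_R)|\le C\int_0^{\varepsilon R}r^{h-\Q}\int_{S_r\cap B(x,R)}\big(|\dd f_R|+|\dd\chi|\big)\,dp\,\frac{dr}r.
\end{equation}
The component of $\dd f_R$ along $r^{-\kappa_a}\theta^a$ is at most $C(r/R)^{\kappa_a}\le Cr/R$. By \eqref{eq:fubini}, the contribution of $\dd f_R$ to \eqref{eq:two} is at most:
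\[
C\int_0^{\varepsilon R}\frac rR\,\phi(B(x,2R))\,\frac{dr}r=C\varepsilon\,\phi(B(x,2R)).
\]
By \eqref{eq:chi}, $\dd\chi(p,r)$ vanishes unless $5r\le\dist(p,E)\le28r$. By \eqref{eq:fubini} and Fubini's theorem, the contribution of $\dd\chi$ is at most:
\[
C\int_0^\infty\phi\big(\{y\in B(x,2R):3r\le\dist(y,E)\le30r\}\big)\frac{dr}r=C\log(10)\,\phi(B(x,2R)\setminus E).
\]
We obtain \eqref{eq:stokes} by letting $l\to\infty$.
\end{proof}

\subsection{Blow-up at Lebesgue points}\label{sub:blow}

\begin{proof}[Proof of Theorem \ref{th:main}(i)]
By Lemmas \ref{lem:cover} and \ref{lem:orient} it is enough to prove the claim almost everywhere on $E$. Fix a basis $\mathcal B$ of the space of closed $k$-covectors of weight $h$. By Lemma \ref{lem:tan}(i), almost every $x\in E$ is a density point of $E$ and a Lebesgue point of all the functions $g_\eta$ with $\eta\in\mathcal B$, extended by zero. Fix such a point.

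Let $\nu\in\Tan_h(\phi,x)$, say $\phi_{x,R_i}\rightharpoonup\nu$. We apply Proposition \ref{prop:conv} with $\A_i=\A_{(x,R_i)}$ and obtain a subsequence and a covector $o$ with $\nu=\lambda\mathcal H^k_{eu}\llcorner V_o$. Note that $o$ does not depend on $\eta$. Let $\eta\in\mathcal B$, and let $f$ and $\varepsilon$ be as in Proposition \ref{prop:stokes}. Since $\A_i^*\eta=R_i^h\eta$, we have:
\begin{equation}\label{eq:scaled}
R_i^{-h}I_{\varepsilon R_i}(f_{R_i})=\int_{\G\times\{\varepsilon\}}f\,\A_i^*(\chi\Omega)\wedge\eta.
\end{equation}

We claim that $\A_i^*(\chi\Omega)\to\Omega^o$ at every point $(p,\varepsilon)$. Proposition \ref{prop:conv} shows that $\A_i^*(\chi\Omega)-(\chi\circ\A_i)\Omega^o\to0$. By \eqref{eq:model} it remains to check that $\chi\circ\A_i(p,\varepsilon)\to1$ when $\dist(p,V_o)<\varepsilon$. In that case $\nu(B(p,\varepsilon))>0$. Since $(\phi\llcorner E)_{x,R_i}\rightharpoonup\nu$, the ball $B(p,\varepsilon)$ meets $\delta_{1/R_i}(x^{-1}E)$ for large $i$, and \eqref{eq:chi} proves the claim.

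The integrands in \eqref{eq:scaled} are uniformly bounded by Proposition \ref{prop:omega}(ii). We may therefore divide \eqref{eq:stokes} by $R_i^h$ and pass to the limit. By the choice of $x$ we get:
\[
\Big|\int_{\G\times\{\varepsilon\}}f\,\Omega^o\wedge\eta-g_\eta(x)\int f\,d\nu\Big|\le C\varepsilon\,\nu(B(0,2)).
\]
Choose $f$ with $\int f\,d\nu\neq0$ and let $\varepsilon\to0$. Lemma \ref{lem:model} yields:
\[
(o/\lambda\,|\,\eta)=g_\eta(x)\qquad\text{for every }\eta\in\mathcal B.
\]
The right-hand side does not depend on $\nu$. Hence, for any two tangents $\nu,\nu'$ at $x$ and a suitable choice of signs, $(\sigma_\nu-\sigma_{\nu'}\,|\,\eta)=0$ for every closed $\eta\in\Lambda^k$ of weight $h$. The normal covectors have weight $\Q-h$, so they pair to zero with covectors of any weight other than $h$. Moreover, the component of weight $h$ of a closed covector is closed. Thus $\sigma_\nu-\sigma_{\nu'}$ pairs to zero with every closed $k$-covector, and it is exact by Lemma \ref{lem:dual}.
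\end{proof}

\section{Construction of measures with rotating tangents}\label{sec:rot}

In this section $h=3$ and $\G=\R^{n_1}\times\R$, with the product:
\[
(u,t)*(u',t')=\big(u+u',\,t+t'+\tfrac12\omega(u,u')\big),
\]
where $\omega$ is a non-zero skew-symmetric bilinear form. The norm $\|(u,t)\|$ is comparable with $|u|+|t|^{1/2}$. For $Y\in\R^{n_1}\setminus\{0\}$ we set $P_Y(s,z):=(sY,z)$ and $\nu_Y:=(P_Y)_\#\mathcal L^2$. This is a flat measure supported on the normal subgroup $\R Y\times\R$, and $\nu_{cY}=|c|^{-1}\nu_Y$.

Subsection \ref{sub:sheets} deals with smooth surfaces and Subsection \ref{sub:corr} describes a single perturbation. The perturbations are iterated in Subsection \ref{sub:iter}.

\subsection{Smooth sheets and their blow-ups}\label{sub:sheets}

The form $\dd t-\frac12\omega(u,\dd u)$ is left-invariant. Given a smooth map $\Phi=(u,t):\R^2\to\G$, we denote by $\alpha$ the pull-back of this form. We define $Y_\Phi:\R^2\to\R^{n_1}$ by:
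\[
\dd u\wedge\alpha=Y_\Phi\,\dd p_1\wedge\dd p_2,
\]
where $p_1,p_2$ are the coordinates of $\R^2$. For instance $Y_{P_Y}=Y$. Fix $Y_*\neq0$. We call $\Phi$ a \emph{sheet} if it is smooth and injective, $Y_\Phi$ never vanishes, and $\Phi=P_{Y_*}$ outside a compact subset of $(0,1)^2$.

For a sheet the form $\alpha$ never vanishes. By the flow-box theorem, near any given point we can write $\alpha=\lambda\,\dd z$, with $\lambda=1$ at that point. Integrating along the level curves of $z$ we find a function $s$ with $\dd s\wedge\dd z=\dd p_1\wedge\dd p_2$. We call $(s,z)$ an \emph{adapted chart} if moreover $1/2\le\lambda\le2$ on its domain. In such a chart $Y_\Phi=\lambda\,\partial_su$.

\begin{lemma}\label{lem:blow}
Suppose that $\Psi_i:[-1,1]^2\to\G$ converge to $P_Y$ in $C^2$, where $Y\ne0$, and that $\rho_i\to0$. Then $\big((\Psi_i)_\#\mathcal L^2\big)_{\Psi_i(0),\rho_i}\rightharpoonup\nu_Y$.
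\end{lemma}

\begin{proof}
After left translations that tend to the identity, we may assume $\Psi_i(0)=0$. Write $\Psi_i=(u_i,t_i)$. After linear changes of variables that tend to the identity, we may also assume that $\dd t_i(0)=\dd z$. Then, uniformly on the domains:
\[
u_i(s,z)=sY+o(1)(|s|+|z|),\qquad t_i(s,z)=z+o(1)(s^2+z^2).
\]
Hence $\delta_{1/\rho_i}\Psi_i(\rho_is,\rho_i^2z)\to P_Y(s,z)$ locally uniformly. Suppose that $\|\Psi_i(s,z)\|\le R\rho_i$. The two expansions first give $|s|+|z|\le C_R\rho_i$, and then the second one gives $|z|\le C_R\rho_i^2$. The claim follows by a change of variables and dominated convergence.
\end{proof}

\subsection{Corrugations}\label{sub:corr}

For $A,B,Y\in\R^{n_1}$ we define:
\begin{equation}\label{eq:D}
D(A,B,Y):=\tfrac12\big(\omega(A,Y)B-\omega(B,Y)A-\omega(A,B)Y\big).
\end{equation}
Let $\Phi$ be a sheet. Divide $[0,1]^2$ into closed squares $S$, so small that each has a neighbourhood with an adapted chart $(s,z)$. For each square choose $\chi_S\in C_c^\infty(\operatorname{int}S;[0,1])$ and $A_S,B_S\in\R^{n_1}$. For $r>0$ we define on $S$:
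\[
v_r:=r\,\chi_S\sqrt\lambda\,\big(A_S\cos(z/r^2)+B_S\sin(z/r^2)\big).
\]
We set $v_r:=0$ outside $[0,1]^2$, and $\Phi^r:=\Phi*(v_r,0)$.

\begin{proposition}\label{prop:corr}
For every $\Lambda\ge1$ there are $\varepsilon_0,c,C>0$, depending only on $\Lambda$ and on $(\G,d)$, with the following property. Suppose that $\Lambda^{-1}\le|Y_\Phi|\le\Lambda$ and that $|A_S|,|B_S|\le\varepsilon$ for all $S$, where $0<\varepsilon\le\varepsilon_0$. Then, for all sufficiently small $r$:
\begin{itemize}
\item[(i)] $d(\Phi^r(p),\Phi(p))\le C\varepsilon r$ for every $p\in\R^2$;
\item[(ii)] $|Y_{\Phi^r}-Y_\Phi|\le C\varepsilon^2$, and on each square $S$:
\[
Y_{\Phi^r}=Y_\Phi+\chi_S^2D(A_S,B_S,Y_\Phi)+G_S\cos(2z/r^2)+H_S\sin(2z/r^2)+O(r),
\]
where $G_S,H_S$ are smooth and do not depend on $r$;
\item[(iii)] for every $p\in\R^2$ there is a smooth embedding $\Xi:[-1,1]^2\to\R^2$ with $\Xi(0)=p$ and constant Jacobian $r^3$, such that:
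\[
\big\|\delta_{1/r}\big(\Phi(p)^{-1}*(\Phi^r\circ\Xi)\big)-P_{Y_\Phi(p)}\big\|_{C^2}\le C\varepsilon,
\]
and $d(\Phi^r(p),\Phi^r(q))\ge cr$ for every $q$ outside the image of $\Xi$;
\item[(iv)] $\Phi^r$ is a sheet.
\end{itemize}
\end{proposition}

\begin{proof}
The constants implicit in $O(\cdot)$ may depend on all the data except $r$ and the point. Claim (i) is clear.

To prove (ii), we drop the index $S$. Put $a:=\chi\sqrt\lambda$, and let $\gamma$ and $\gamma'$ be the values at $z/r^2$ of $A\cos+B\sin$ and of its derivative. Then $v_r=ra\gamma$ and $\dd v_r=r\gamma\,\dd a+r^{-1}a\gamma'\,\dd z$. We have $\Phi^r=(u+v_r,t+\frac12\omega(u,v_r))$ and $\omega(\gamma,\gamma')=\omega(A,B)$. So the form $\alpha^r$ associated with $\Phi^r$ is:
\[
\alpha^r=\alpha-\omega(v_r,\dd u)-\tfrac12\omega(v_r,\dd v_r)=\big(1-\tfrac12\chi^2\omega(A,B)\big)\lambda\,\dd z-ra\,\omega(\gamma,\dd u).
\]
Computing $(\dd u+\dd v_r)\wedge\alpha^r$ we find:
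\[
Y_{\Phi^r}=Y_\Phi+\chi^2\big(\omega(\gamma,Y_\Phi)\gamma'-\tfrac12\omega(A,B)Y_\Phi\big)+O(r).
\]
The double-angle formulas give (ii).

We turn to (iii). If $p\in[0,1]^2$, we use the chart of a square $S$ containing $p$. Otherwise we use the standard coordinates, which are adapted in a neighbourhood of $p$ of fixed size on which $v_r=0$. Let $(s_0,z_0)$ be the coordinates of $p$ and let $\lambda_0:=\lambda(p)$. We define $\Xi(\xi_1,\xi_2)$ as the point with coordinates $(s_0+r\lambda_0\xi_1,\ z_0+r^2\xi_2/\lambda_0)$.

The map $(\tilde u,\tilde t):=\Phi(p)^{-1}*\Phi$ vanishes at $p$ and satisfies $\dd\tilde t=\lambda\,\dd z+\frac12\omega(\tilde u,\dd\tilde u)$. Therefore, at $p$:
\begin{equation}\label{eq:taylor}
\partial_s\tilde u=Y_\Phi(p)/\lambda_0,\qquad\partial_z\tilde t=\lambda_0,\qquad\partial_s\tilde t=\partial_s^2\tilde t=0.
\end{equation}
By Taylor's formula, $\delta_{1/r}(\tilde u,\tilde t)\circ\Xi=P_{Y_\Phi(p)}+O(r)$ in $C^2$. For small $r$ the image of $\Xi$ misses the supports of the cut-offs of the other squares, and $\|r^{-1}v_r\circ\Xi\|_{C^2}\le C\varepsilon$. Since the group law is polynomial, the first estimate in (iii) follows.

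Let $q$ have coordinates $(s,z)$ and put $\varpi:=|s-s_0|+|z-z_0|^{1/2}$. By \eqref{eq:taylor}:
\[
\tilde u(q)=(s-s_0)Y_\Phi(p)/\lambda_0+O(\varpi^2),\qquad\tilde t(q)=\lambda_0(z-z_0)+O(\varpi^3).
\]
Hence $d(\Phi(p),\Phi(q))\ge4c\varpi$ whenever $|p-q|\le\beta$, where $c$ depends only on $\Lambda$ and $(\G,d)$, and $\beta>0$ does not depend on $p$ or $r$. If $q$ is not in the image of $\Xi$, then $\varpi\ge r/2$. On the other hand, $d(\Phi(p),\Phi(q))$ has a positive lower bound on $\{|p-q|\ge\beta\}$, because $\Phi$ is continuous, injective and equal to $P_{Y_*}$ outside a compact set. So for small $r$ we have $d(\Phi(p),\Phi(q))\ge2cr$ for all $q$ outside the image of $\Xi$. Together with (i), this completes the proof of (iii) if $\varepsilon_0$ is small.

Finally, $Y_{\Phi^r}$ never vanishes, by (ii). If $\Phi^r(p)=\Phi^r(q)$, then $q$ lies in the image of $\Xi$ by (iii). A map on a square that is close enough in $C^1$ to an injective linear map is injective. Hence $p=q$ if $\varepsilon_0$ is small, which proves (iv).
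\end{proof}

\subsection{The iteration}\label{sub:iter}

\begin{proposition}\label{prop:iter}
Let $Y_*\ne0$ and $M,\delta>0$, and let $\mathcal K\subseteq\R^{n_1}\setminus\{0\}$ be compact. For $j\ge2$ let $b_j:\R^{n_1}\to\R^{n_1}$ be a continuous map that vanishes outside $\mathcal K$. Suppose that for every $j$ and $Y$:
\begin{equation}\label{eq:adm}
b_j(Y)=D(A,B,Y)\qquad\text{for some $A,B$ with }|A|,|B|\le Mj^{-1/2}.
\end{equation}
Then for every sufficiently large $j_0$ there is a non-zero $\PP_3^*$-rectifiable measure $\phi$ with the following property. For $\phi$-almost every $x$ there are sequences $(Y_j)_{j\ge j_0}$ and $(R_j)_{j\ge j_0}$ in $\R^{n_1}$, with $Y_{j_0}=Y_*$, such that:
\begin{itemize}
\item[(i)] the vectors $Z_j:=Y_j+R_j$ satisfy $Z_j=Z_{j-1}+b_j(Y_{j-1})$ for $j>j_0$,
\item[(ii)] $|R_j|\le\delta$ for all $j$, $R_j\to0$ and $\sum_j|R_j|/j<\infty$,
\item[(iii)] $\Tan_3(\phi,x)=\{\nu_Y:Y\text{ is a cluster point of }(Y_j)\}$.
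\end{itemize}
\end{proposition}

\begin{proof}
Fix $\Lambda\ge2$ with $\mathcal K\cup\{Y_*\}\subseteq\{2/\Lambda\le|Y|\le\Lambda/2\}$, and set $\varepsilon_j:=Mj^{-1/2}$. The constants below do not depend on $j_0$.

\emph{Step 1: the sheets.} Let $\Phi_{j_0}:=P_{Y_*}$. We construct sheets $\Phi_j$ such that $Y_j:=Y_{\Phi_j}$ is everywhere within distance $1/\Lambda$ of $\mathcal K\cup\{Y_*\}$. In particular $\Lambda^{-1}\le|Y_j|\le\Lambda$.

Given $\Phi_{j-1}$, take a subdivision on whose squares $Y_{j-1}$ oscillates by less than $1/(2\Lambda)$. On a square $S$ with centre $p_S$, choose $A_S,B_S$ as in \eqref{eq:adm} for $Y=Y_{j-1}(p_S)$. Take them equal to $0$ if this vector is not in $\mathcal K$. Let $\Phi_j:=\Phi_{j-1}^{r_j}$, where $r_j$ is so small that Proposition \ref{prop:corr} applies with $\varepsilon=\varepsilon_j$, and $r_j\le r_{j-1}/2$ (we set $r_{j_0}:=1$). On the squares with $Y_{j-1}(p_S)\notin\mathcal K$ nothing changes. On the others $|Y_j-Y_{j-1}|\le C/j\le1/(2\Lambda)$, provided $j_0$ is large. So the induction continues.

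On $[0,1]^2$ define:
\[
e_j:=Y_j-Y_{j-1}-b_j(Y_{j-1}),\qquad\text{so that }|e_j|\le C/j.
\]
We can make the above choices so that, in addition:
\begin{equation}\label{eq:orth}
\Big|\int_{[0,1]^2}\langle e_i,e_j\rangle\,d\mathcal L^2\Big|\le2^{-j}\qquad\text{for }j_0<i<j.
\end{equation}
Indeed, by Proposition \ref{prop:corr}(ii), $e_j$ is the sum of two terms. The first equals $\chi_S^2D(A_S,B_S,Y_{j-1})-b_j(Y_{j-1})$ on $S$. Its $L^1$ norm is as small as we wish if the subdivision is fine and $\chi_S=1$ on most of $S$. Once these data are fixed, the second term tends weakly to $0$ in $L^2$ as $r_j\to0$, by the Riemann--Lebesgue lemma.

\emph{Step 2: the errors.} By \eqref{eq:orth} and the bound on $|e_j|$, the series $R_j:=\sum_{i>j}e_i$ converges in $L^2([0,1]^2)$, and $\|R_j\|_{L^2}^2\le C/j$. Thus (i) holds almost everywhere, and so does $\sum_j|R_j|/j<\infty$. With $l:=\lceil\sqrt j\,\rceil$ we have $|R_j|\le|R_{l^2}|+Cj^{-1/2}$, while:
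\[
\int_{[0,1]^2}\sum_{l\ge\sqrt{j_0}}|R_{l^2}|^2\,d\mathcal L^2\le Cj_0^{-1/2}.
\]
Hence $R_j\to0$ almost everywhere. If $j_0$ is large, Chebyshev's inequality gives a compact set $H\subseteq[0,1]^2$ of positive measure at every point of which (i) and (ii) hold.

\emph{Step 3: the tangents.} By Proposition \ref{prop:corr}(i), the $\Phi_j$ converge uniformly to a continuous proper map $\Phi$, and:
\begin{equation}\label{eq:tail}
\sup_pd(\Phi(p),\Phi_j(p))\le C\varepsilon_{j+1}r_{j+1}.
\end{equation}
Let $\mu:=\Phi_\#\mathcal L^2$ and $\mu^j:=(\Phi_j)_\#\mathcal L^2$. Fix $p\in\R^2$ and $\rho_i\to0$, and define $j=j(i)$ by:
\[
\sqrt{\varepsilon_{j+1}}\,r_{j+1}\le\rho_i<\sqrt{\varepsilon_j}\,r_j.
\]
We claim that if $Y_{j(i)-1}(p)\to Y$, then $\mu_{\Phi(p),\rho_i}\rightharpoonup\nu_Y$.

Let $\Xi_j$ be the embedding given by Proposition \ref{prop:corr}(iii) at the $j$-th step. The maps $\Psi_i:=\delta_{1/r_j}(\Phi_{j-1}(p)^{-1}*(\Phi_j\circ\Xi_j))$ converge to $P_Y$ in $C^2$, and $\rho_i/r_j\to0$. Again by Proposition \ref{prop:corr}(iii), the measures $(\mu^j)_{\Phi_j(p),\rho_i}$ and $((\Psi_i)_\#\mathcal L^2)_{\Psi_i(0),\rho_i/r_j}$ agree on $B(0,cr_j/\rho_i)$. Lemma \ref{lem:blow} then shows that $(\mu^j)_{\Phi_j(p),\rho_i}\rightharpoonup\nu_Y$. The right-hand side of \eqref{eq:tail} is $o(\rho_i)$. Hence $\delta_{1/\rho_i}(\Phi(p)^{-1}\Phi(q))$ is obtained from $\delta_{1/\rho_i}(\Phi_j(p)^{-1}\Phi_j(q))$ by multiplying on the left and on the right by elements that tend to $0$ uniformly in $q$. This changes the values of a test function in $C_c(\G)$ by $o(1)$, and only on a fixed compact set. The claim follows.

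Every sequence $\rho_i\to0$ has a subsequence to which the claim applies, and every cluster point of $(Y_j(p))$ arises from some sequence of radii. Therefore $\mu$ has positive and finite lower and upper densities at $\Phi(p)$, and its tangents there are those described in (iii). Since $\mu(\Phi(H))\ge\mathcal L^2(H)>0$, Lemma \ref{lem:tan}(i) shows that $\phi:=\mu\llcorner\Phi(H)$ has all the required properties.
\end{proof}

\section{Conclusions and discussion of the results}\label{sec:end}

We first draw the consequences of Section \ref{sec:class}, and then those of Section \ref{sec:rot}.

\subsection{Rectifiability}

\begin{proof}[Proof of Theorem \ref{th:main}(ii) and (iii)]
We begin with (iii). For almost every $x$ the set $\Tan_h(\phi,x)$ is connected, and by (i) its elements have the same class up to sign. If one of them, say $\nu$, is supported on a rigid subgroup, then $\Tan_h(\phi,x)=\{\nu\}$. Hence $\phi_{x,r}\rightharpoonup\nu$ and $r^{-h}\phi(B(x,r))\to\nu(B(0,1))$.

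To prove (ii), fix a uniform set $E$ and a countable dense subset $\mathscr L$ of $\Gr(\Q-h)$. Let $x\in E$ be a point where (i) holds and where some tangent $\nu$ has a complemented support $V$. Transversality is an open condition, so $V\oplus L=\R^N$ for some $L\in\mathscr L$. Let $\eta$ be the normal covector of a Haar measure of $L$. By Lemma \ref{lem:dual}, $\eta$ is closed and:
\[
(\sigma_{\nu'}\,|\,\eta)=\pm(\sigma_\nu\,|\,\eta)\ne0\qquad\text{for every }\nu'\in\Tan_h(\phi,x).
\]
This means that $L\cap\supp\nu'=\{0\}$ for every tangent $\nu'$ at $x$.

We claim that for some $i\in\N$ the point $x$ belongs to the compact set:
\[
E_{L,i}:=\big\{x'\in E:\dist(x'^{-1}y,L)\ge d(x',y)/i\ \text{ for all }y\in E\cap B(x',1/i)\big\}.
\]
Otherwise there are $y_i\in E\setminus\{x\}$ with $r_i:=d(x,y_i)\to0$ and $\dist(x^{-1}y_i,L)<r_i/i$. Along a subsequence $\phi_{x,r_i}\rightharpoonup\nu'$ and $\delta_{1/r_i}(x^{-1}y_i)\to y\in L$, with $\|y\|=1$. Lemma \ref{lem:near} gives $y\in\supp\nu'$, which is a contradiction.

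It remains to split each of the countably many sets $E_{L,i}$ so obtained into finitely many pieces of diameter less than $1/i$. Let $x,y$ lie in the same piece, and write $w:=x^{-1}y=w_V*w_L$ for a fixed complement $V$ of $L$. Then $\|w\|/i\le\dist(w^{-1},L)\le\|w_V\|$. Hence $\|w_L\|\le(i+1)\|w_V\|$, which is \eqref{eq:graph}.
\end{proof}

The passage from unique tangents to $C^1_\G$-surfaces is known, see \cite{MSSC} for $\HH^n$. We include the short argument.

\begin{proposition}\label{prop:C1}
Let $\phi$ be $\PP^*_h$-rectifiable. Suppose that for almost every $x$ it has a single tangent $\nu_x$, whose support $V(x)$ contains $V_2\oplus\ldots\oplus V_s$. Then $\phi$ is carried by countably many $C^1_\G$-surfaces of codimension $m=\Q-h$.
\end{proposition}

\begin{proof}
By Egorov's theorem it suffices to consider a compact set $E$ on which $\phi_{x,r}\to\nu_x$ uniformly. Then $x\mapsto\nu_x$ is continuous on $E$, and $E$ is uniform. After a finite subdivision, $V(x)^\perp\subseteq V_1$ has an orthonormal basis $\mathfrak n_1(x),\ldots,\mathfrak n_m(x)$ that is continuous on $E$.

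Let $x_i\ne y_i$ be points of $E$ converging to $x$, and put $r_i:=d(x_i,y_i)$. Then $\phi_{x_i,r_i}\rightharpoonup\nu_x$. By Lemma \ref{lem:near}, every cluster point of $\delta_{1/r_i}(x_i^{-1}y_i)$ lies in $V(x)$. So each $\mathfrak n_a$ satisfies the hypothesis of Theorem \ref{th:whitney}. We obtain a $C^1_\G$ map $f:\G\to\R^m$ that vanishes on $E$ and whose horizontal gradient has rank $m$ near $E$.
\end{proof}

For $h=\Q-1$, Theorem \ref{th:main}(iii) and Propositions \ref{prop:rigid}(a) and \ref{prop:C1} give a new proof of the rectifiability criterion of \cite{Merlo}. The absolute continuity with respect to the Hausdorff measure, which is also asserted there, follows in every dimension from the finiteness of the upper density.

\begin{proof}[Proof of Theorem \ref{th:heis}(i)]
Write $\HH^n=\R^{2n}\times\R$ as in Section \ref{sec:rot}, with $\omega$ the standard symplectic form. A homogeneous subgroup is either an isotropic subspace of $\R^{2n}$, of dimension at most $n$, or has the form $W\times\R$, of Hausdorff dimension $\dim W+2$. If $h\ge n+2$, we apply Proposition \ref{prop:rigid}(c), Theorem \ref{th:main}(iii) and Proposition \ref{prop:C1}.

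Let $h\le2$. At almost every point, either all the tangents are supported on the centre, or one of them is supported on an isotropic subspace $V$. In the second case $V^\perp$ is a normal complement of $V$. So $V$ is rigid by Proposition \ref{prop:rigid}(b), and Theorem \ref{th:main}(iii) applies.
\end{proof}

\subsection{Counterexamples}

\begin{proof}[Proof of Theorem \ref{th:counter}]
The group $\HH^1\times\R$ corresponds to $n_1=3$ and $\omega(u,u')=u_1u_2'-u_2u_1'$. Let $\mathbf e_1,\mathbf e_2,\mathbf e_3$ be the standard basis of $\R^3$. By \eqref{eq:D}:
\[
D(a\mathbf e_1,b\mathbf e_3,Y)=\tfrac12ab\,\langle Y,\mathbf e_2\rangle\,\mathbf e_3.
\]
Let $I:=\mathbf e_2+[-2,2]\mathbf e_3$. Let $\xi:\R^3\to[0,1]$ be a continuous function that equals $1$ within distance $1/4$ of $I$ and vanishes beyond distance $1/2$. Put $\gamma_j:=\sin(\log j)$ and $b_j(Y):=(\gamma_j-\gamma_{j-1})\xi(Y)\mathbf e_3$. Condition \eqref{eq:adm} holds, because $|\gamma_j-\gamma_{j-1}|\le2/j$ and $\langle Y,\mathbf e_2\rangle\ge1/2$ on $\supp\xi$.

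We apply Proposition \ref{prop:iter} with $Y_*=\mathbf e_2$ and $\delta=1/8$. By induction on $j$ we have $\xi(Y_j)=1$ and:
\[
Y_j=\mathbf e_2+(\gamma_j-\gamma_{j_0})\mathbf e_3+R_{j_0}-R_j.
\]
The cluster points of $(Y_j)$ therefore form a segment of length $2$ parallel to $\mathbf e_3$, on which $\langle Y,\mathbf e_2\rangle\ge3/4$. The corresponding normal subgroups $\R Y\times\R$ are pairwise distinct. All of them are complemented by the horizontal subgroup $\spn\{\mathbf e_1,\mathbf e_3\}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:heis}(ii)]
Since $0\le h-3\le n-2$, the group $\HH^n$ contains the direct product $\HH^2\times\R^{h-3}$ as a homogeneous subgroup. Here $\R^{h-3}$ is an isotropic subspace of the last $2n-4$ horizontal coordinates. For $Y\in\R^4\setminus\{0\}$ define:
\[
\varrho(Y):=\big[(\nu_Y\otimes\mathcal L^{h-3})(B(0,1))\big]^{-1}.
\]
This function is positive, continuous and homogeneous of degree $1$. If $\phi'$ is a $\PP_3^*$-rectifiable measure on $\HH^2$, the rescalings of $\phi:=\phi'\otimes\mathcal L^{h-3}$ at $(x,y)$ are $\phi'_{x,r}\otimes\mathcal L^{h-3}$, and $\phi$ is $\PP_h^*$-rectifiable. It is therefore enough to apply Proposition \ref{prop:iter} in $\HH^2$ in such a way that $\varrho(Y_j)\to1$ and $(Y_j)$ has two linearly independent cluster points.

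\emph{Step 1: admissible directions.} Identify $\R^4$ with $\mathbb C^2$, so that $\omega(u,u')=\langle\mathsf Ju,u'\rangle$, where $\mathsf J$ is the multiplication by $i$. Let $Y\neq0$ and let $b\neq0$ be orthogonal to $\mathsf JY$. Write $b=\beta Y+b'$, with $b'$ in the $\mathsf J$-invariant plane $\Pi:=\{Y,\mathsf JY\}^\perp$. Choose $B\in\Pi$ and $a\in\R$ with $|B|=|b|^{1/2}$ and $aB=2b'$, and set:
\[
A:=-a\,\frac{\mathsf JY}{|Y|^2}+2\beta\,\frac{\mathsf JB}{|B|^2}.
\]
Then $\omega(A,Y)=a$, $\omega(B,Y)=0$ and $\omega(A,B)=-2\beta$. Hence $D(A,B,Y)=b$, and $|A|\le4|b|^{1/2}/|Y|$.

\emph{Step 2: the recursion.} The real-linear isometry $\mathsf K(u_1,u_2):=(-\bar u_2,\bar u_1)$ satisfies $\mathsf KY\perp Y$ and $\mathsf KY\perp\mathsf JY$. Fix $\Lambda\ge4$ such that $\varrho(Y)\le1/2$ for $0<|Y|\le3/\Lambda$, and $\varrho(Y)\ge2$ for $|Y|\ge\Lambda/4$. Let $\xi\in C_c(\R^4\setminus\{0\})$ be equal to $1$ on $\{1/(2\Lambda)\le|Y|\le2\Lambda\}$, and define:
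\[
b_j(Y):=\frac{\xi(Y)}j\Big((1-\varrho(Y))Y+\frac{\mathsf KY}{\log j}\Big).
\]
By Step 1 these maps satisfy \eqref{eq:adm}. We apply Proposition \ref{prop:iter} with $|Y_*|=1$, a small $\delta<1/(2\Lambda)$ and a large $j_0$.

We claim that $1/\Lambda\le|Z_j|\le\Lambda$ for all $j$. This is true for $j=j_0$. If it is true for $j-1$, then $\xi(Y_{j-1})=1$ and:
\[
|Z_j|^2-|Z_{j-1}|^2=\frac2j\Big((1-\varrho(Y_{j-1}))|Y_{j-1}|^2+O(\delta+1/j)\Big),
\]
with a constant depending only on $\Lambda$ and $\varrho$. For small $\delta$ and large $j_0$, this quantity is positive if $|Z_{j-1}|\le2/\Lambda$ and negative if $|Z_{j-1}|\ge\Lambda/2$. Since also $|Z_j-Z_{j-1}|\le C/j\le1/\Lambda$, the claim follows.

\emph{Step 3: the density.} Let $t_j:=\sum_{i\le j}1/i$ and let $Z(t)$ be the piecewise affine curve with $Z(t_j)=Z_j$. It is Lipschitz. Since $R_j\to0$, it satisfies $Z'=(1-\varrho(Z))Z+o(1)$ as $t\to\infty$. Apply the Arzel\`a--Ascoli theorem to the curves $Z(t_j+\cdot)$. It shows that every cluster point of $(Y_j)$ lies on a solution of $Z'=(1-\varrho(Z))Z$ that is defined on all of $\R$ and stays in a compact subset of $\R^4\setminus\{0\}$. Such a solution moves along a ray, so $\varrho(Z)$ solves the logistic equation $\varrho'=(1-\varrho)\varrho$. The only positive solution of this equation that is bounded away from $0$ and $\infty$ on $\R$ is the constant $1$. Hence $\varrho(Y_j)\to1$.

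\emph{Step 4: the rotation.} Put $y_j:=Z_j/|Z_j|$. The differential of $Z\mapsto Z/|Z|$ sends $Z$ to $0$ and $\mathsf KZ$ to $\mathsf KZ/|Z|$. Therefore:
\[
y_j-y_{j-1}=\frac{\mathsf Ky_{j-1}}{j\log j}+O\Big(\frac{|R_{j-1}|}j+\frac1{j^2}\Big),
\]
and the error terms are summable by Proposition \ref{prop:iter}(ii). Suppose that $y_j$ converged to some $y$. Taking scalar products with $\mathsf Ky$ and summing, we would get $\sum_j1/(j\log j)<\infty$, which is false. So $(y_j)$ has more than one cluster point. Its cluster set is connected, because $y_j-y_{j-1}\to0$. It therefore contains two linearly independent vectors, and so does the cluster set of $(Y_j)$.
\end{proof}

\subsection{Discussion of the results}

The Density Problem of \cite{Merlo} asks for a left-invariant distance on $\G$, which we understand to be homogeneous, such that a measure has positive and finite $\alpha$-density almost everywhere if and only if $\alpha$ is an integer and the measure is $\PP_\alpha$-rectifiable. By Theorem \ref{th:heis}(ii) no such distance exists on $\HH^n$ for $n\ge2$. Our examples do have flat tangents. They leave open the weaker statement that, for a suitable distance, the existence of the density implies $\PP^*_\alpha$-rectifiability.

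The example of Theorem \ref{th:counter} shows that Theorem \ref{th:main}(i) cannot be improved from classes to covectors. There the normal covector of $\nu_Y$ is the contraction of $\dd u_1\wedge\dd u_2\wedge\dd u_3$ with $Y$. Moving $Y$ along $\mathbf e_3$ adds to it a multiple of $\dd u_1\wedge\dd u_2$, and these multiples are precisely the exact $2$-covectors.

Rigidity is sufficient for the uniqueness of the tangent subgroup, but it is not necessary. The centre of $\HH^1$ is not rigid, and yet it is the only element of $\Gr(2)$. Theorem \ref{th:heis} decides the question in the Heisenberg groups. For a general Carnot group we do not know an algebraic description of all the dimensions $h$ in which $\PP_h^*$-rectifiability implies $\PP_h$-rectifiability.

\appendix

\section{Rigid subgroups}\label{app}

In this appendix we verify rigidity in four cases. We start with a standard fact of symplectic linear algebra.

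\begin{lemma}\label{lem:iso}
In a symplectic space of dimension $2n$, every subspace $W$ of codimension at most $n$ has an isotropic complement.
\end{lemma}

\begin{proof}
Take $W_0\subseteq W$ of dimension $n$, and let $2a$ be the rank of the symplectic form on $W_0$. There is a symplectic basis $e_i,f_i$ in which $W_0$ is spanned by $e_i,f_i$ for $i\le a$ and by $e_i$ for $i>2a$. The vectors $e_i+e_{a+i}$ and $f_i-f_{a+i}$ for $i\le a$, together with $f_i$ for $i>2a$, span an isotropic complement $L_0$ of $W_0$. Any complement of $L_0\cap W$ in $L_0$ is as required.
\end{proof}

Part (c) of the next proposition is close to the analysis of vertical planes in Rumin's complex carried out in \cite{Vittone}. We give a direct proof.

\begin{proposition}\label{prop:rigid}
A subgroup $V\in\Gr(h)$ is rigid in each of the following cases:
\begin{itemize}
\item[(a)] $h=\Q-1$;
\item[(b)] $V$ has a normal complementary subgroup;
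\item[(c)] $\G=\HH^n$ and $h\ge n+2$;
\item[(d)] $h=\Q-2$, and for every non-zero $\ell\in V_2^*$ the form $\ell([\cdot,\cdot])$ has rank at least $6$ on $V_1$.
\end{itemize}
\end{proposition}

\begin{proof}
Let $\nu$ be a Haar measure of $V$. Let $\nu'\in\M(h)$ be supported on $V'$, and suppose that the normal covectors $\sigma$ and $\sigma'$ of $\nu$ and $\nu'$, with suitable signs, have the same class. We show that there are at most two possibilities for $\nu'$. If $V$ is complemented, then $[\sigma]\ne0$ by Lemma \ref{lem:dual}, since $\sigma$ pairs non-trivially with the normal covector of the complement. In that case $\dim V'=\dim V$, and $\nu'$ is determined by $V'$.

(a) Here $\sigma$ and $\sigma'$ are $1$-covectors, and the only exact $1$-covector is $0$.

(b) Let $L$ be a normal complement. Take a graded basis $Z_1,\ldots,Z_k$ of the stratified algebra $\mathfrak g/L$, and let $\zeta^1,\ldots,\zeta^k\in\Lambda^1$ be the pull-backs of the dual basis. The covector $\eta:=\zeta^1\wedge\ldots\wedge\zeta^k$ is closed, so $(\sigma'\,|\,\eta)=(\sigma\,|\,\eta)\ne0$. Hence $V'$ projects isomorphically on $\mathfrak g/L$. Let $Z_a'\in V'$ be the lift of $Z_a$.

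Suppose that $Z_a$ is horizontal, and let $\beta\in V_1^*$. Let $\eta_{a,\beta}$ be obtained from $\eta$ by replacing $\zeta^a$ with $\beta$. It is closed, because $\beta$ and all the $(k-1)$-covectors of $\mathfrak g/L$ are closed. The functional $(\sigma'\,|\,\cdot)$ is a multiple of the evaluation on $Z_1'\wedge\ldots\wedge Z_k'$. Therefore:
\[
\beta(Z_a')=\frac{(\sigma'\,|\,\eta_{a,\beta})}{(\sigma'\,|\,\eta)}=\frac{(\sigma\,|\,\eta_{a,\beta})}{(\sigma\,|\,\eta)}.
\]
The same formula holds for the lifts to $V$, so $V'\cap V_1=V\cap V_1$. Both subgroups are generated by their first layers, and so $V'=V$.

(c) We have $V=W\times\R$ and $V'=W'\times\R$, where $W,W'\subseteq\R^{2n}$ have codimension $m=2n+2-h\le n$. By Lemma \ref{lem:iso}, $V$ is complemented. Exact covectors vanish on abelian subalgebras, so $\sigma=\sigma'$ on every isotropic $m$-plane. We denote symplectic orthogonals by a superscript $\omega$.

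We claim that every $w\in W\setminus W'$ belongs to $(W')^\omega$. If not, $W'\cap w^\omega$ has codimension $m$ in $w^\omega$ and does not contain $w$. Its image in the $(2n-2)$-dimensional symplectic space $w^\omega/\R w$ then has codimension $m-1$. By Lemma \ref{lem:iso} this image has an isotropic complement. The preimage of the complement is an isotropic $m$-plane that contains $w$ and is transversal to $W'$. On this plane $\sigma$ vanishes and $\sigma'$ does not, which is a contradiction.

If $W\ne W'$, the set $W\setminus W'$ spans $W$, and so $W\subseteq(W')^\omega$. Comparing dimensions we get $m=n$ and $W'=W^\omega$. Thus there are at most two possibilities for $V'$.

(d) A proper subalgebra cannot contain $V_1$. So every element of $\Gr(\Q-2)$ contains $V_2\oplus\ldots\oplus V_s$, and $\sigma,\sigma'$ are simple $2$-covectors on $V_1$. Their difference has rank at most $4$. Being exact of weight $2$, it equals $\dd\ell=-\ell([\cdot,\cdot])$ for some $\ell\in V_2^*$. The rank assumption forces $\ell=0$, and hence $\nu'=\nu$.
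\end{proof}

\end{document}
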